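\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\len}{\operatorname{Len}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Polterovich's conjecture for generic domains]{Conservation of nodal length and Polterovich's conjecture for generic planar domains}
\author{Claude}
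\date{Autonomous unpublished manuscript}

\begin{abstract}
Pleijel showed that the $k$-th eigenfunction of a planar domain has at most $(0.691\ldots+o(1))k$ nodal domains, and Polterovich conjectured that the constant can be lowered to $2/\pi=0.636\ldots$. We prove the conjecture for generic domains, with the much smaller constant $1/j=0.415\ldots$, where $j$ is the first zero of $J_0$. The same constant bounds the number of closed nodal components in every smooth domain. The proof uses the nesting tree to share out the nodal length, rather than the area, among the nodal domains. For non-generic domains we reduce the conjecture to eigenfunctions with more than $0.44k$ singular points, and that case remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Pleijel's constant for planar domains}

Let $\Omega\subseteq\R^2$ be a bounded connected open set, and let $\lambda_1\le\lambda_2\le\ldots$ be the eigenvalues of $-\Delta$ on $\Omega$, with Dirichlet or Neumann conditions. Let $u_k$ be any real eigenfunction with eigenvalue $\lambda_k$. The \emph{nodal set} of an eigenfunction $u$ is $\Zc(u)=\{x\in\Omega:u(x)=0\}$. The connected components of $\Omega\setminus\Zc(u)$ are its \emph{nodal domains}, and $\Nc(u)$ denotes their number.

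Courant's theorem gives $\Nc(u_k)\le k$. Pleijel \cite{Pl} sharpened this, in the Dirichlet case, to
\begin{equation}\label{eq:pleijel}
\limsup_{k\to\infty}\frac{\Nc(u_k)}{k}\le\frac{4}{j^2}=0.6916\ldots,
\end{equation}
where $j=2.4048\ldots$ is the first positive zero of the Bessel function $J_0$. His argument shares out the area of $\Omega$: by the Faber--Krahn inequality, each nodal domain takes at least $\pi j^2/\lambda_k$ of it. The Neumann case is due to Polterovich \cite{Po} and L\'ena \cite{Le}. Polterovich \cite{Po} conjectured that every regular planar domain satisfies
\begin{equation}\label{eq:conj}
\limsup_{k\to\infty}\frac{\Nc(u_k)}{k}\le\frac2\pi=0.6366\ldots,
\end{equation}
which is the value attained by the product eigenfunctions of a rectangle \cite{BGS}.

The gap between \eqref{eq:pleijel} and \eqref{eq:conj} has hardly narrowed. Bourgain \cite{Bo} and Steinerberger \cite{St} exploited the fact that discs do not tile the plane, and Bourgain's explicit gain is about $3\cdot10^{-9}$. These arguments use only that the nodal domains are disjoint sets with a given first eigenvalue. The tiling by regular hexagons shows that no argument of this kind can reach $0.675$, see \cite{HH}. Exact values are known for some domains in which the variables separate, such as the disc, where the upper limit is $0.4613\ldots$ \cite{Bob}. To our knowledge, nothing beyond Bourgain's bound was known for a generic domain.

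\subsection{The nesting tree and conservation laws}

Our approach comes from the study of random fields. Beliaev, Muirhead and Wigman \cite{BMW}, building on Sarnak and Wigman \cite{SW}, arrange the nodal domains of a Gaussian field in a tree whose edges are the nodal components. Euler's formula for this tree, and the additivity of volume, give exact identities for sums over nodal domains. Whether these identities survive in the limit depends only on the domains that reach the boundary of a large box.

We apply this scheme to a single deterministic eigenfunction, with \emph{length} as the conserved quantity. In a tree, every vertex but the root has one parent edge. So if the nodal set is smooth, each interior nodal domain owns its outer boundary and shares it with no other. This boundary has length at least $2\pi j/\sqrt\lambda$. On the other hand, Bernstein's theory of functions of exponential type suggests that there is at most $\sqrt\lambda/2$ of nodal length per unit area. Together with Weyl's law, the two bounds would give $\Nc(u_k)\le(1/j+o(1))k$.

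The second bound is false as stated, even in the disc (see \S\ref{sec:examples}). The known upper bounds for the nodal length, due to Donnelly and Fefferman \cite{DF88} for analytic metrics and announced in \cite{OA} for smooth surfaces, have the right order but unspecified constants. Our main analytic step is a sharp local substitute: excess length can occur only on a null set or where the eigenfunction is evanescent, and these places carry a negligible number of nodal domains.

\subsection{Nodal counts for planar domains}

Near a zero $x\in\Omega$ at which $u$ vanishes to order $m(x)$, the nodal set consists of $2m(x)$ smooth arcs leaving $x$ at equal angles \cite{Ch}. Hence $\Zc(u)$ is a locally finite graph with positive even degrees. We call $x$ \emph{singular} if $m(x)\ge2$, and set
\[
\Sc(u):=\sum_{x\in\Zc(u)}(m(x)-1)\in[0,\infty].
\]
A \emph{nodal component} is a connected component of $\Zc(u)$. It is \emph{closed} if it is compact, and $\Cc(u)$ denotes the number of closed nodal components.

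\begin{definition}[Admissible problems]\label{def:adm}
The Dirichlet problem on $\Omega$ is \emph{admissible} if $\Omega$ is convex or has $C^1$ boundary. The Neumann problem is admissible if $\Omega$ has $C^\infty$ boundary.
\end{definition}

\begin{theorem}\label{thm:main}
For every admissible problem, and every choice of the eigenfunctions $u_k$,
\begin{equation}\label{eq:main}
\limsup_{k\to\infty}\frac{\Nc(u_k)+\Cc(u_k)}{k}\le\frac2j ,
\end{equation}
and $\Cc(u_k)\le\Nc(u_k)\le\Cc(u_k)+\Sc(u_k)+o(k)$. Consequently,
\begin{equation}\label{eq:cons}
\Cc(u_k)\le\frac kj+o(k)\qquad\text{and}\qquad \Nc(u_k)\le\frac kj+\frac{\Sc(u_k)}2+o(k).
\end{equation}
\end{theorem}

Singular points disappear under a generic perturbation of the boundary, and so Theorem \ref{thm:main} settles the generic case of Polterovich's conjecture.

\begin{theorem}\label{thm:generic}
Let $\Omega_0\subseteq\R^2$ be a smooth bounded domain, and let $r\ge5$ be an integer. For a residual set of $C^r$ embeddings $F:\overline{\Omega_0}\to\R^2$, the Dirichlet eigenfunctions of $F(\Omega_0)$ satisfy
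\[
\limsup_{k\to\infty}\frac{\Nc(u_k)}{k}\le\frac1j=0.4158\ldots<\frac2\pi .
\]
\end{theorem}

We do not prove \eqref{eq:conj} for every domain. Since $2(2/\pi-1/j)=0.4415\ldots$, the bound \eqref{eq:cons} proves it along every sequence of eigenfunctions with $\Sc(u_k)\le0.44k$. A counterexample would therefore need a positive density of singular points, more than $69\%$ of the density found in the extremal chessboard pattern.

\subsection{Spherical harmonics}

On the sphere the length bound is elementary, and the argument gives an inequality in every degree. Eremenko, Jakobson and Nadirashvili \cite{EJN} constructed spherical harmonics of degree $\ell$ with $(1/4+o(1))\ell^2$ nodal ovals, to be compared with the upper bound of about $0.69\ell^2$ from Pleijel's method. Leydold \cite{Ley} conjectured that the largest possible number of nodal domains is $(\ell+1)^2/2$ for odd $\ell$ and $\ell(\ell+2)/2$ for even $\ell$.

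\begin{theorem}\label{thm:sphere}
Let $u$ be a non-zero real spherical harmonic of degree $\ell\ge1$ on $S^2$, and let $\cos\theta_\ell$ be the largest zero of the Legendre polynomial $P_\ell$. Then the number of nodal components of $u$ is at most
\[
\frac{\ell}{\sin\theta_\ell}=\Big(\frac1j+o(1)\Big)\ell^2 .
\]
If $u$ has no singular points, then $\Nc(u)$ obeys the bound conjectured by Leydold.
\end{theorem}

\section{Outline of the paper}

We first test the results on examples, and then reduce Theorem \ref{thm:main} to three propositions.

\subsection{Examples}\label{sec:examples}

\subsubsection{Rectangles}
For the product eigenfunctions with nearly square cells, both $\Nc$ and $\Sc$ are $(2/\pi+o(1))k$, while $\Cc=0$. So the term involving $\Sc$ cannot be dropped from \eqref{eq:cons}.

\subsubsection{Many ovals in the square}
The constant in the bound for $\Cc$ cannot be less than $\sqrt3/(2\pi)=0.275\ldots$. To see this, we resolve the crossings of a product eigenfunction, as in \cite{EJN}. The equation $b^2=3a^2+4a+2$ has infinitely many solutions in positive integers, given by $3a+2+b\sqrt3=(5+3\sqrt3)(7+4\sqrt3)^i$. For each of them
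\[
\sin(ax_1)\sin(bx_2)+\epsilon\sin((2a+1)x_1)\sin(x_2)
\]
is a Dirichlet eigenfunction of $(0,\pi)^2$. At every interior crossing of the first term, the second term equals $\epsilon\sin x_1\sin x_2$. Hence, for small $\epsilon>0$, each interior negative cell becomes an oval. There are $(\sqrt3/2+o(1))a^2$ such cells, and $k\sim\pi a^2$.

\subsubsection{The disc}
The Dirichlet eigenfunction of the unit disc with angular frequency $m$ and no nodal circle has $\sqrt\lambda\sim m$, and it vanishes on $m$ diameters. Its nodal length $2m$ exceeds $\sqrt\lambda|\Omega|/2$ for large $m$. The excess lies in the region where the eigenfunction is exponentially small. A local model for such a region is
\begin{equation}\label{eq:evan}
e^{\mu px_1}\cos\big(\mu\sqrt{1+p^2}\,x_2\big),\qquad p\neq0,
\end{equation}
which solves $\Delta u+\mu^2u=0$. It has a large nodal length when $p$ is large, but no bounded nodal domain.

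\subsection{Outline of the proofs of the main results}

Write $\mu=\sqrt\lambda$, and normalise eigenfunctions in $L^2(\Omega)$, so that $\|\nabla u\|_2=\mu$. Admissibility is used only through the following known facts, valid for $\mu\ge1$.

\begin{enumerate}
\item[$(\Omega1)$] Weyl's law: $\lambda_k|\Omega|\sim4\pi k$.
\item[$(\Omega2)$] Every nodal domain has area at least $c\mu^{-2}$.
\item[$(\Omega3)$] For some fixed disc $B\Subset\Omega$, we have $\|u\|_{L^2(B)}\ge e^{-C\mu}$.
\end{enumerate}
For $(\Omega2)$, apply the inequalities $\|w\|_2^4\le|D|\,\|w\|_4^4$ and $\|w\|_4^4\le C\|w\|_2^2\|w\|_{H^1}^2$ to $w=u\mathbf 1_D$, where $D$ is the nodal domain. The estimate $(\Omega3)$ is proved in \cite{DF90} for smooth boundaries and both boundary conditions, and in \cite{AEWZ} for the Dirichlet problem on a class of Lipschitz domains that includes the $C^1$ and the convex ones.

\smallskip\noindent\textbf{Step 1.} We begin by counting zeros on lines. For a unit vector $e$, define a measure $W_e$ on $\Omega$ by
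\begin{equation}\label{eq:W}
W_e(f):=\int_{e^\perp}\ \sum_{x\in\Zc(u)\cap(y+\R e)}f(x)\,dy=\int_{\Zc(u)}f\,|\nu\cdot e|\,ds .
\end{equation}
Here $\nu$ is the unit normal to $\Zc(u)$, and the second equality is the area formula.

\begin{proposition}\label{prop:zeros}
Every sequence of eigenfunctions with $\mu\to\infty$ has a subsequence for which there exist a Borel set $E\subseteq\Omega$ of full measure and a Borel map $p:E\to\R^2$ with the following property. For each unit vector $e$, there is a locally finite measure $w_e$ on $\Omega$ such that
\begin{equation}\label{eq:limW}
\limsup\mu^{-1}W_e(f)\le w_e(f)
\end{equation}
for all non-negative $f\in C_c(\Omega)$, and such that
\begin{equation}\label{eq:density}
w_e\le\frac1\pi\sqrt{1+|p(x)|^2}\;\dist(e,\R p(x))\,dx\qquad\text{on }E.
\end{equation}
\end{proposition}

The vector $p(x)$ is the local rate of exponential growth, and \eqref{eq:evan} shows that \eqref{eq:density} is sharp. Where $p=0$, the density in \eqref{eq:density} is Bernstein's $1/\pi$ in every direction. Where $p\ne0$, it vanishes in the direction of $p$.

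\smallskip\noindent\textbf{Step 2.} From now on we work along a subsequence given by Proposition \ref{prop:zeros}. Fix a compact set $A\subseteq\Omega$, and a compact neighbourhood $A'\subseteq\Omega$ of it. Given a square grid of mesh $\mu^{-1/2}$, let $\Qc$ be the family of its open cells whose closures meet $A$, and let $\Sigma$ be the union of their boundaries. For large $\mu$, these closures lie in $A'$. By \eqref{eq:limW}, we have $W_e(A')=O(\mu)$ for both coordinate directions. Averaging over translations, we can therefore place the grid so that
\begin{equation}\label{eq:grid}
\#(\Zc(u)\cap\Sigma)=O(\mu^{3/2}).
\end{equation}

\begin{definition}[Confined domains and components]
A nodal domain or nodal component is \emph{confined} if it lies in one of the cells $Q\in\Qc$. We write $\Nc^\circ$ and $\Cc^\circ$ for the numbers of confined domains and components. We write $\Mc(Q)$ for the total number of domains and components that lie in $Q$.
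\end{definition}

The next proposition is the deterministic counterpart of the analysis of boundary components in \cite{BMW}.

\begin{proposition}\label{prop:boundary}
There is a quantity $\Ec=C_\Omega|\Omega\setminus A|\,\mu^2+O(\mu^{3/2})$, with $C_\Omega$ independent of $A$, such that
\[
\Nc-\Nc^\circ\le\Ec,\qquad \Cc-\Cc^\circ\le\Ec,\qquad \Cc\le\Nc\le\Cc+\Sc+\Ec .
\]
\end{proposition}

\smallskip\noindent\textbf{Step 3.} Finally, in each cell we share out the area, the zeros on lines, and the length.

\begin{proposition}\label{prop:share}
For every $Q\in\Qc$ and every unit vector $e$,
\begin{enumerate}[(a)]
\item $\Mc(Q)\le\dfrac{2\mu^2}{\pi j^2}\,|Q|$;
\smallskip
\item $\Mc(Q)\le\dfrac{2\mu}{\pi}\,W_e(Q)$;
\smallskip
\item $\Mc(Q)\le\dfrac{\mu}{\pi j}\,\len(\Zc(u)\cap Q)$.
\end{enumerate}
\end{proposition}

Part (a) allows us to ignore the null set $\Omega\setminus E$. Part (b) will be used where $p\ne0$, and part (c) where $p=0$. Propositions \ref{prop:boundary} and \ref{prop:share} are proved in Section \ref{s:tree}, and Proposition \ref{prop:zeros} in Section \ref{s:zeros}. The three theorems are deduced in Section \ref{s:main}.

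\section{Analysis of the nesting tree}\label{s:tree}

A \emph{face} of a compact set $K\subseteq\R^2$ is a connected component of $\R^2\setminus K$. We use the following form of the tree structure, which allows for singular points.

\begin{lemma}\label{l:child}
To each closed nodal component $K$ one can assign a nodal domain $D_K$ that lies in a bounded face of $K$ and whose closure meets $K$. Any such assignment is injective.
\end{lemma}

\begin{proof}
The finite graph $K$ has all degrees at least two, so it contains a cycle. Let $D_K$ be the nodal domain on the inner side of an edge of this cycle.

Suppose that $D_K=D_{K'}$ with $K\neq K'$. The set $K'$ is connected, is disjoint from $K$, and meets $\overline{D_K}$. It therefore lies in a bounded face of $K$. In the same way, $K$ lies in a bounded face of $K'$. This is impossible, as one sees by considering a point of $K\cup K'$ farthest from the origin.
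\end{proof}

\subsection{Proof of Proposition \ref{prop:boundary}}

Let $P$ be the union of the closures of the cells in $\Qc$. A nodal domain that is not confined either meets $\Sigma$ or avoids $P$. The set $\Sigma$ consists of $O(\mu)$ segments, so by \eqref{eq:grid} there are $O(\mu^{3/2})$ domains of the first kind. Those of the second kind lie in $\Omega\setminus A$, so by $(\Omega2)$ there are at most $c^{-1}|\Omega\setminus A|\mu^2$ of them. This bounds $\Nc-\Nc^\circ$.

Similarly, a closed component that is not confined either meets $\Sigma$ or avoids $P$. There are $O(\mu^{3/2})$ of the first kind. If $K$ avoids $P$, then $D_K$ is not confined, since $\overline{D_K}$ meets $K$. By Lemma \ref{l:child}, there are at most $\Nc-\Nc^\circ$ such components. This bounds $\Cc-\Cc^\circ$. The same lemma gives $\Cc\le\Nc$.

It remains to bound $\Nc$ from above. The set $Y=\Zc(u)\cap P$ is a finite planar graph. As vertices we take its singular points, its points on $\Sigma$, and one point on each remaining loop. Every confined domain is a bounded face of $Y$. By Euler's formula, the number of bounded faces is
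\[
\#\{\text{components of }Y\}+\sum_{\text{vertices }x}\Big(\frac{\deg x}2-1\Big).
\]
A component of $Y$ either meets $\Sigma$ or is a confined nodal component. Also, $\deg x\le2m(x)$. Hence $\Nc^\circ\le\Cc^\circ+\#(\Zc(u)\cap\Sigma)+\Sc$, and the result follows from \eqref{eq:grid}. \qed

\subsection{Proof of Proposition \ref{prop:share}}

Let $D\subseteq Q$ be a nodal domain. Since $\overline D\subseteq\Omega$ and $u$ vanishes on $\partial D$, the first Dirichlet eigenvalue of $D$ is $\mu^2$. If $K\subseteq Q$ is a nodal component, then $D_K\subseteq Q$. So by Lemma \ref{l:child}, $\Mc(Q)$ is at most twice the number of nodal domains in $Q$. Part (a) now follows from the Faber--Krahn inequality
\begin{equation}\label{eq:FK}
|D|\ge\pi j^2/\mu^2 .
\end{equation}

For part (b), compare $D$ with an infinite strip. This shows that the projection of $D$ to $e^\perp$ is an interval of length at least $\pi/\mu$. Almost every line parallel to $e$ contains finitely many zeros in $\overline Q$, and none on $\partial Q$. Such a line enters each domain $D\subseteq Q$ that it meets at a zero in $Q$, and different domains are entered at different zeros. Integrating over the lines, we find that $Q$ contains at most $\mu W_e(Q)/\pi$ nodal domains.

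We turn to part (c). Let $X\subseteq Q$ be a nodal domain or a nodal component. Let $\widehat X$ be $X$ with its holes filled, that is, the complement of the unbounded component of $\R^2\setminus X$. Then $\partial\widehat X\subseteq\Zc(u)\cap\overline Q$, and $\widehat X$ is open if $X$ is a domain. In both cases $\widehat X$ contains a nodal domain. By \eqref{eq:FK} and the isoperimetric inequality,
\begin{equation}\label{eq:iso}
\len(\partial\widehat X)\ge2\pi j/\mu .
\end{equation}

We claim that a non-singular point $x\in\Zc(u)$ lies on at most two of the sets $\partial\widehat X$. There are three candidates for $X$: the component $K$ through $x$, and the domains $D_+$ and $D_-$ on the two sides of $x$. Suppose that $K\subseteq Q$ and $x\in\partial\widehat K$. Then one of the two domains, say $D_+$, lies in the unbounded face of $K$. The compact set $K$ is at positive distance from the rest of the nodal set. So the Riemann map of the unbounded face provides an annular collar around $\widehat K$ that is free of zeros. The collar is connected and meets $D_+$, hence it lies in $D_+$. Thus $D_+$ surrounds $K$. If $D_+\subseteq Q$, then $x$ belongs to the open set $\widehat{D_+}$, and not to its boundary. This proves the claim.

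The singular points in $\overline Q$ and the zeros on $\partial Q$ are finite in number. Summing \eqref{eq:iso} over $X$ therefore gives $\Mc(Q)\cdot2\pi j/\mu\le2\len(\Zc(u)\cap Q)$, which is (c). \qed

\section{The density of zeros on lines}\label{s:zeros}

In this section we prove Proposition \ref{prop:zeros}. Counting complex zeros by Jensen's formula goes back to \cite{DF88}, and limits of $\mu^{-1}\log|u|$ in the complex domain were studied by Zelditch \cite{Ze} for ergodic eigenfunctions. Here the limit is unknown, and we determine its first-order growth at almost every real point.

We need the following facts \cite[Theorem 4.1.9]{Ho}. Let $v_n$ be subharmonic functions on a connected open set, locally uniformly bounded above.
\begin{enumerate}
\item[(H1)] Either $v_n\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v\not\equiv-\infty$. If the $v_n$ are plurisubharmonic, then so is $v$.
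\item[(H2)] If $v_n\to v$ in $L^1_{\rm loc}$, then $\limsup\,\sup_K(v_n+f)\le\sup_K(v+f)$ for every compact $K$ and continuous $f$.
\item[(H3)] If $v_n\to v$ in $L^1_{\rm loc}$, then $\int v_n\,d\sigma\to\int v\,d\sigma>-\infty$ for every compactly supported positive measure $\sigma$ with continuous potential. In the plane, this applies to a measure with bounded density on a segment.
\end{enumerate}

Our first lemma reproduces an eigenfunction by a heat kernel at complex time. For $z\in\C^2$ write $z^2=z_1^2+z_2^2$, and for $\Re t>0$ set
\[
G_t(z):=\frac{\mu}{4\pi t}\exp\Big(\mu t-\frac{\mu z^2}{4t}\Big).
\]

\begin{lemma}\label{l:gauss}
Suppose that $\Omega$ contains the closed disc of radius $2\rho$ about $x_0$, and let $\Re\tau>0$. There are constants $c=c(\tau)>0$ and $C=C(\tau,\rho)$ such that the following holds. Every eigenfunction with $\mu\ge1$ extends holomorphically to $\{z\in\C^2:|z-x_0|<c\rho\}$, and there, for $0<r\le1$,
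\begin{equation}\label{eq:gauss}
|u(z)|\le\int_{|x-x_0|\le2\rho}|G_{r\tau}(z-x)\,u(x)|\,dx+Ce^{\mu(C-c\rho^2/r)} .
\end{equation}
\end{lemma}

Apply Lemma \ref{l:gauss} with $\tau=r=1$ around each point of $\Omega$. All eigenfunctions then extend to a fixed connected neighbourhood $U\subseteq\C^2$ of $\Omega$, which we take to be a union of balls with real centres. The plurisubharmonic functions $v_\mu:=\mu^{-1}\log|u|$ are locally uniformly bounded above on $U$. By $(\Omega3)$ they do not tend to $-\infty$. So by (H1), along a subsequence,
\begin{equation}\label{eq:v}
v_\mu\to v\quad\text{in }L^1_{\rm loc}(U),
\end{equation}
where $v\not\equiv-\infty$ is plurisubharmonic. This is the subsequence in Proposition \ref{prop:zeros}.

The second lemma holds for every such $v$, and does not use the equation.

\begin{lemma}\label{l:diff}
There exist a Borel set $E\subseteq\Omega$ of full measure and a Borel map $p:E\to\R^2$ such that, for every $x\in E$, the value $v(x)$ is finite and
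\begin{align}
v(x+z)&\le v(x)+O(|z|) &&\text{as }z\to0\text{ in }\C^2,\label{eq:calm}\\
v(x+\xi)&\le v(x)+p(x)\cdot\xi+o(|\xi|) &&\text{as }\xi\to0\text{ in }\R^2.\label{eq:super}
\end{align}
\end{lemma}

The third lemma uses the equation to pass from real to imaginary directions.

\begin{lemma}\label{l:growth}
Let $x\in E$ and $p=p(x)$. For all $\xi,y\in\R^2$,
\[
\limsup_{r\downarrow0}\frac{v(x+r(\xi+iy))-v(x)}{r}\le p\cdot\xi+\sqrt{1+|p|^2}\;\dist(y,\R p).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:zeros} assuming Lemmas \ref{l:gauss}--\ref{l:growth}]
Rotate the coordinates so that $e=(1,0)$. The statement is local, so we work in a bidisc $D_1\times D_2\Subset U$ with real centre. Put $I=D_2\cap\R$. For $x_2\in I$, let $\sigma_{\mu,x_2}$ and $\sigma_{x_2}$ be the Riesz measures $\frac1{2\pi}\Delta$ of $v_\mu(\cdot,x_2)$ and $v(\cdot,x_2)$ on $D_1$. They are defined for almost every $x_2$, since a polar set has zero length. The measure $\sigma_{\mu,x_2}$ gives mass at least $\mu^{-1}$ to each zero of $u(\cdot,x_2)$. Define measures on $D_1\times I$ by
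\[
\sigma_\mu=\int_I\sigma_{\mu,x_2}\,dx_2,\qquad\sigma=\int_I\sigma_{x_2}\,dx_2 ,
\]
so that $\mu^{-1}W_e\le\sigma_\mu$.

We claim that $\sigma_\mu\to\sigma$ vaguely. Let $\psi\ge0$ be a test function on $D_1$. The functions $z_2\mapsto\int v_\mu(z_1,z_2)\psi(z_1)$, with integration against area measure on $D_1$, are subharmonic on $D_2$. By \eqref{eq:v} they converge in $L^1_{\rm loc}(D_2)$. By (H3) they also converge when integrated against any test function on $I$. The Laplacian of a test function on $D_1$ is a difference of two such functions $\psi$. Hence $\sigma$ is locally finite, and $\sigma_\mu\to\sigma$ on products of test functions. As the measures are positive, the claim follows.

Let $w_e$ be the restriction of $\sigma$ to the real plane. This does not depend on the choice of bidisc. The real plane is closed, so vague convergence gives \eqref{eq:limW}.

Now fix $x=(x_1,x_2)\in E$, and put $h(x)=\sqrt{1+|p(x)|^2}\dist(e,\R p(x))$. Let $n(s)$ be the $\sigma_{x_2}$-mass of the closed disc of radius $s$ about $x_1$. Jensen's formula reads
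\[
\int_0^r\frac{n(s)}s\,ds=\frac1{2\pi}\int_0^{2\pi}\big(v(x_1+re^{i\theta},x_2)-v(x)\big)\,d\theta .
\]
Divide by $r$ and let $r\downarrow0$. By \eqref{eq:calm} we may use Fatou's lemma. By Lemma \ref{l:growth}, the upper limit is then at most
\[
\frac1{2\pi}\int_0^{2\pi}\big((p(x)\cdot e)\cos\theta+h(x)|\sin\theta|\big)\,d\theta=\frac{2h(x)}\pi .
\]
Therefore $\liminf_{s\downarrow0}n(s)/(2s)\le h(x)/\pi$ at every point of $E$. By the differentiation theorem for measures on a line, $\sigma_{x_2}\le\pi^{-1}h\,dx_1$ on the slice of $E$ at height $x_2$. Integrating over $x_2$ gives \eqref{eq:density}.
\end{proof}

It remains to prove the three lemmas.

\begin{proof}[Proof of Lemma \ref{l:gauss}]
Take $x_0=0$. Let $0\le\chi\le1$ be a smooth function that equals $1$ on $\{|x|\le\rho\}$ and is supported in $\{|x|\le2\rho\}$. The function
\[
R:=(\Delta+\mu^2)(\chi u)=2\nabla\chi\cdot\nabla u+u\Delta\chi
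\]
vanishes on $\{|x|<\rho\}$ and satisfies $\|R\|_1\le C\mu$.

Put $t=r\tau$. We have $\mu\,\partial_tG_t=(\Delta+\mu^2)G_t$, and $G_{st}$ is an approximate identity on $\R^2$ as $s\downarrow0$. Integrating $\frac{d}{ds}\,G_{st}*(\chi u)$ over $0<s\le1$ gives, for real $z$ with $|z|<\rho$,
\begin{equation}\label{eq:repr}
u(z)=\int G_t(z-x)\chi(x)u(x)\,dx-\frac t\mu\int_0^1\!\!\int G_{st}(z-x)R(x)\,dx\,ds .
\end{equation}

Let $0<c<1$, and consider complex $z$ with $|z|<c\rho$ and real $x$ with $|x|\ge\rho$. Then $|(z-x)^2-x^2|\le3c|x|^2$, while $\Re(x^2/\tau)=|x|^2\Re(1/\tau)$. So for small enough $c=c(\tau)$ we have $\Re((z-x)^2/\tau)\ge8c\rho^2$. With $L=c\mu\rho^2/r$, it follows that
\[
\Big|\frac t\mu G_{st}(z-x)\Big|\le\frac{e^{\mu|\tau|}}{4\pi s}\,e^{-2L/s}\le\frac{e^{\mu|\tau|}}{4\pi L}\,e^{-L},\qquad0<s\le1 .
\]
Hence the right-hand side of \eqref{eq:repr} is holomorphic in $\{|z|<c\rho\}$, and obeys \eqref{eq:gauss}.
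\end{proof}

\begin{proof}[Proof of Lemma \ref{l:diff}]
We start in one variable. Let $w\not\equiv-\infty$ be subharmonic in a disc with real centre. We claim that, at almost every real point $x$ of the disc,
\begin{equation}\label{eq:1d}
w(x)>-\infty\qquad\text{and}\qquad w(x+\zeta)\le w(x)+O(|\zeta|)\quad\text{as }\zeta\to0\text{ in }\C .
\end{equation}
By the Riesz decomposition, we may assume that $w(\zeta)=\int\log|\zeta-a|\,d\sigma(a)$, where $\sigma$ is a finite positive measure with compact support. By symmetry, it suffices to consider $\Im\zeta\ge0$. Put $a^-=\Re a-i|\Im a|$ and
\[
w^*(\zeta)=\int\log|\zeta-a^-|\,d\sigma(a).
\]
Then $w\le w^*$ in the closed upper half-plane, with equality on $\R$. Moreover $w^*(x+iy)$ decreases to $w(x)$ as $y\downarrow0$. In the open upper half-plane $w^*$ is harmonic, and $2\partial w^*=\int(\zeta-a^-)^{-1}d\sigma(a)$ has non-positive imaginary part. By Fatou's theorem, $\nabla w^*$ is therefore bounded in the truncated cone $\{x+\xi+iy:|\xi|\le y\le1,\ y>0\}$ for almost every $x$. For such $x$ the value $w(x)$ is finite, and
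\[
w(x+\zeta)\le w^*(x+\Re\zeta+i|\zeta|)\le w(x)+O(|\zeta|).
\]
This proves \eqref{eq:1d}.

Next, take a bidisc $D_1\times D_2\Subset U$ with real centre. For almost every real $x_1$, the function $v(x_1,\cdot)$ is not identically $-\infty$. Also, $v$ is bounded above on the closed bidisc. So by \eqref{eq:1d}, for almost every real point $x$ of the bidisc, $v(x)$ is finite and there is a positive integer $m$ with
\begin{equation}\label{eq:contact}
v(x_1,z_2)\le v(x)+m|z_2-x_2|\qquad\text{for all }z_2\in\overline{D_2}.
\end{equation}
For fixed $m$ and $x_2$, define
\[
w_{m,x_2}(z_1):=\max_{z_2\in\overline{D_2}}\big(v(z_1,z_2)-m|z_2-x_2|\big).
\]
This function is upper semicontinuous and is a supremum of subharmonic functions, so it is subharmonic. It is not identically $-\infty$. Hence it satisfies \eqref{eq:1d} at almost every real $x_1$. When \eqref{eq:contact} holds, we have $w_{m,x_2}(x_1)=v(x)$. By Fubini's theorem, almost every real $x$ thus satisfies, for some $m$,
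\[
v(x+z)\le w_{m,x_2}(x_1+z_1)+m|z_2|\le v(x)+O(|z|).
\]
This is \eqref{eq:calm}.

Finally, we use the standard argument for Stepanov's theorem. Let $B\subseteq\Omega$ be a closed disc, and set $\phi_m(x)=\max_{x'\in B}(v(x')-m|x-x'|)$. The function $\phi_m$ is Lipschitz, and $\phi_m\ge v$ on $B$. At every point of $B$ where $v$ is finite and \eqref{eq:calm} holds, we have $\phi_m(x)=v(x)$ for some integer $m$. By Rademacher's theorem, all the $\phi_m$ are differentiable at almost every $x$. Then \eqref{eq:super} holds with $p(x)=\nabla\phi_m(x)$, for the least such $m$. Covering $\Omega$ by countably many discs completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:growth}]
Translate so that the given point of $E$ is the origin. Fix a small $\rho>0$, and fix $\tau=a+ib$ with $a>0$. For $0<r\le1$, define
\[
\Psi_r(z):=\max_{x\in\R^2,\ |x|\le2\rho}\Big[v(x)+\Re\Big(r\tau-\frac{(z-x)^2}{4r\tau}\Big)\Big].
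\]
By \eqref{eq:gauss} and (H2), for every $z$ in a neighbourhood of the origin that does not depend on $r$,
\[
\limsup v_\mu(z)\le\max\{\Psi_r(z),\,C-c\rho^2/r\}.
\]
By \eqref{eq:v}, the same bound holds for $v(z)$ almost everywhere. The right-hand side is continuous in $z$, so by the sub-mean value inequality the bound holds for $v(z)$ everywhere in this neighbourhood.

Now replace $z$ by $rz$ and $x$ by $rx$, and let $r\downarrow0$. The term $C-c\rho^2/r$ tends to $-\infty$. We have $v(x)\le v(0)+C'|x|$ for $|x|\le2\rho$, and the quadratic part is negative definite in $x$. So only a bounded set of the rescaled variable $x$ matters, and there we can apply \eqref{eq:super}. We obtain
\[
\limsup_{r\downarrow0}\frac{v(rz)-v(0)}r\le\max_{x\in\R^2}\Big[p\cdot x+a-\Re\frac{(z-x)^2}{4\tau}\Big].
\]
For $z=\xi+iy$ and $x=\xi+x'$, the expression in brackets is
\[
p\cdot\xi+a+p\cdot x'-\frac{a(|x'|^2-|y|^2)-2b\,x'\cdot y}{4(a^2+b^2)} .
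\]
Completing the square in $x'$, we find that its maximum is
\[
p\cdot\xi+a(1+|p|^2)+\frac{|y+2bp|^2}{4a}.
\]
The infimum over $b\in\R$ and $a>0$ is $p\cdot\xi+\sqrt{1+|p|^2}\dist(y,\R p)$.
\end{proof}

\section{The number of nodal domains}\label{s:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every sequence of eigenfunctions with $\mu\to\infty$ has a subsequence to which Propositions \ref{prop:zeros}, \ref{prop:boundary} and \ref{prop:share} apply, for every compact $A\subseteq\Omega$. Since $|\Omega\setminus A|$ can be made arbitrarily small, Proposition \ref{prop:boundary} and $(\Omega1)$ give $\Cc\le\Nc\le\Cc+\Sc+o(k)$.

To prove \eqref{eq:main}, choose such a subsequence along which $(\Nc+\Cc)/k$ tends to its upper limit, and fix $A$. Consider the densities
\[
g_\mu:=\mu^{-2}\sum_{Q\in\Qc}\frac{\Mc(Q)}{|Q|}\,\mathbf 1_Q .
\]
They are uniformly bounded, by Proposition \ref{prop:share}(a). Passing to a further subsequence, we may assume that they converge weak-$*$ in $L^\infty(\Omega)$ to some $g\ge0$. In particular,
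\begin{equation}\label{eq:total}
\mu^{-2}(\Nc^\circ+\Cc^\circ)\to\int_\Omega g\,dx .
\end{equation}

Let $e_1,\ldots,e_M$ be the unit vectors at angles $\pi i/M$, for $1\le i\le M$. As $M\to\infty$,
\[
c_M:=\min_{|\nu|=1}\frac1M\sum_{i=1}^M|\nu\cdot e_i|\to\frac2\pi .
\]
By \eqref{eq:W}, the length measure of $\Zc(u)$ is at most $(Mc_M)^{-1}\sum_iW_{e_i}$. We now multiply the inequalities (b) and (c) of Proposition \ref{prop:share} by the mean over $Q$ of a non-negative $f\in C_c(\Omega)$, and sum over $Q$. The cells shrink to points, $f$ is uniformly continuous, and $W_e(A')=O(\mu)$. So \eqref{eq:limW} gives the inequalities of measures
\begin{equation}\label{eq:two}
g\,dx\le\frac2\pi\,w_e\qquad\text{and}\qquad g\,dx\le\frac1{\pi j\,Mc_M}\sum_{i=1}^Mw_{e_i}.
\end{equation}

We restrict \eqref{eq:two} to the set $E$ of full measure, and insert \eqref{eq:density}. The first inequality, applied to a countable dense set of directions $e$, shows that $g=0$ almost everywhere on $\{p\ne0\}$. The second shows that $g\le1/(\pi^2jc_M)$ almost everywhere on $\{p=0\}$. Letting $M\to\infty$, we conclude that
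\[
g\le\frac1{2\pi j}\qquad\text{almost everywhere in }\Omega .
\]
By \eqref{eq:total} and Proposition \ref{prop:boundary},
\[
\limsup\mu^{-2}(\Nc+\Cc)\le\frac{|\Omega|}{2\pi j}+2C_\Omega|\Omega\setminus A| .
\]
Since $A$ is arbitrary and $\mu^2|\Omega|\sim4\pi k$, this is \eqref{eq:main}. The bounds \eqref{eq:cons} follow from $2\Cc\le\Nc+\Cc$ and $2\Nc\le\Nc+\Cc+\Sc+o(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Uhlenbeck \cite{Uh} proved that, for a residual set of $C^r$ embeddings $F$, the Dirichlet eigenvalues of $F(\Omega_0)$ are simple and zero is a regular value of every eigenfunction in the interior of $F(\Omega_0)$. For such $F$ we have $\Sc(u_k)=0$ for all $k$. The Dirichlet problem on $F(\Omega_0)$ is admissible, so \eqref{eq:cons} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Put $\lambda=\ell(\ell+1)$. On almost every great circle, $u$ is a non-zero trigonometric polynomial of degree at most $\ell$, so it has at most $2\ell$ zeros. By Crofton's formula, the nodal length is at most $2\pi\ell$. This bound is well known, see for example \cite{Gi}.

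Each nodal component contains a Jordan curve, and each side of this curve contains a nodal domain. The spherical cap of radius $\theta_\ell\le\pi/2$ has first Dirichlet eigenvalue $\lambda$. By the spherical Faber--Krahn inequality, both sides of the curve have at least the area of this cap. By the spherical isoperimetric inequality, the curve has length at least $2\pi\sin\theta_\ell$. Different components are disjoint, so there are at most $\ell/\sin\theta_\ell$ of them. The asymptotic form follows from the classical relation $\ell\theta_\ell\to j$.

If $u$ has no singular points, then its nesting graph is a tree, and so $\Nc(u)\le1+\ell/\sin\theta_\ell$. For $\ell=1$ this equals $2$, as required. Let $\ell\ge2$, and let $x_i$ be the zeros of $P_\ell$. Then
\[
\frac1{(1-\cos\theta_\ell)^2}\le\sum_i\frac1{(1-x_i)^2}=P_\ell'(1)^2-P_\ell''(1)=\frac{\lambda(\lambda+2)}8 .
\]
Thus $1-\cos\theta_\ell\ge y:=\sqrt8/(\lambda+1)$, where $y<0.41$. It follows that
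\[
\sin^2\theta_\ell\ge y(2-y)\ge\frac4{\lambda+1}\ge\frac4{(\ell+1)^2}.
\]
Hence $\Nc(u)\le1+\ell(\ell+1)/2\le\ell(\ell+2)/2$, which is at most Leydold's value for either parity of $\ell$.
\end{proof}

\end{document}
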